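\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Anticyclotomic $\mu$-invariants and Special Values at Eisenstein Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve and let $K_\infty$ be the anticyclotomic $\Z_p$-extension of an imaginary quadratic field $K$, in the definite case. We prove the anticyclotomic analogue of Greenberg's conjecture: if $p$ is odd, good, ordinary and unramified in $K$, then some curve isogenous to $E$ has a cotorsion Selmer group over $K_\infty$ with $\mu=0$. We compute the analytic $\mu$-invariant as a maximum over the isogeny class, and so obtain the $\mu$-part of the main conjecture for that curve. For odd good primes $l\neq p$ unramified in $K$, the same maximum is the exact $l$-adic valuation of almost all the special values $L^{\mathrm{al}}(E,\chi)$, and the $l$-part of the Birch and Swinnerton-Dyer formula holds for the corresponding twists. Nothing is assumed about the residual representation.
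\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ of conductor $N$, and let $K$ be an imaginary quadratic field whose discriminant $-d_K$ is prime to $N$. Write $N=N^+N^-$, where the primes of $N^+$ split in $K$ and those of $N^-$ are inert. We assume that $N^-$ is squarefree and has an odd number of prime factors. Fix an odd prime $p\nmid Nd_K$, let $K_\infty=\bigcup K_n$ be the anticyclotomic $\Z_p$-extension of $K$, and put $\Gamma=\Gal(K_\infty/K)$. In 2002, Vatsal \cite{V1} used Ratner's theorems to prove the non-vanishing of $L(E/K,\chi,1)$ for characters $\chi$ of $\Gamma$ of large order.

In 2003, Vatsal \cite{V2} turned to the valuations of these numbers at a prime $\lambda$ of $\overline{\Q}$ above $l$ and, for $l=p$, to the $\mu$-invariant of the $p$-adic $L$-function. His answer involves a ratio of congruence numbers and an Eisenstein constant. Hamieh \cite{Ham}, in extending this work to totally real fields, observed that the argument for the Eisenstein term gives only an inequality, and asked whether it is sharp. When $E[p]$ is far from being reducible, Pollack and Weston found a local formula and matched it with the Selmer group.

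\begin{theorem}[\cite{PW}]\label{pw}
Suppose that $N$ is squarefree, that $p\geq5$ is ordinary, and that the representation on $E[p]$ is surjective and ramified at every prime $r\mid N^-$ with $r\equiv\pm1\bmod p$. Then $\Sel_{p^\infty}(E/K_\infty)$ has $\mu=0$, and the $p$-adic $L$-function, normalized by the canonical period, has $\mu=\sum_{r\mid N^-}\ord_p c_r(E)$.
\end{theorem}

Here $c_r(E)$ is the valuation at $r$ of the minimal discriminant, which is the Tamagawa number of $E$ over $K_r$. The primes of $N^-$ split completely in $K_\infty$, and the $\mu$-part of the main conjecture says that the analytic $\mu$-invariant exceeds that of the Selmer group by the sum above.

When $E[p]$ is reducible, all these quantities vary in the isogeny class. In the cyclotomic tower, Greenberg \cite{Gr} conjectured that some member of the class has $\mu=0$; see \cite{LY} for recent work on the reducible case. In the anticyclotomic tower, reducible primes were studied by Castella, Grossi, Lee and Skinner \cite{CGLS} for $N^-=1$ and $p$ split, and by Kundu and Ray \cite{KR}. Our goal is to settle the definite case, both for $l=p$ and for $l\neq p$, with no condition on $E[l]$.

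Let $\ord$ be the valuation at $\lambda$ with $\ord(l)=1$. Put $\Omega_E=\int_{E(\mathbb{C})}|\omega\wedge\bar\omega|$ for a N\'eron differential $\omega$. For $\chi$ of conductor $p^n$, set
$$L^{\mathrm{al}}(E,\chi)=p^n\sqrt{d_K}\,\frac{L(E/K,\chi,1)}{\Omega_E}.$$
If $p$ is ordinary with unit root $\alpha$, let $L_p(E)\in\Z_p[[\Gamma]]\otimes\Q$ be the element whose value at ramified $\chi$ is $\alpha^{-2n}L^{\mathrm{al}}(E,\chi)$. Finally, define
\begin{equation}\label{max}
m(E)=\max_{E'}\Big(\ord\frac{\Omega_{E'}}{\Omega_E}+\sum_{r\mid N^-}\ord c_r(E')\Big),
\end{equation}
where $E'$ runs over the curves isogenous to $E$ over $\Q$.

\begin{theorem}\label{main}
Let $l\nmid 2Nd_K$ be a prime. There is a curve $E^\flat$ attaining the maximum in \eqref{max} with the following properties.
\begin{enumerate}
\item Suppose that $l=p$ is ordinary. Then $\Sel_{p^\infty}(E^\flat/K_\infty)$ is cotorsion over $\Z_p[[\Gamma]]$ with $\mu=0$, and
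$$\mu(L_p(E))=m(E).$$
\item Suppose that $l\neq p$. Then $\Sel_{l^\infty}(E^\flat/K_n)$ is independent of $n$ for $n\gg0$, and
$$\ord L^{\mathrm{al}}(E,\chi)=m(E)$$
for all but finitely many finite-order characters $\chi$ of $\Gamma$.
\end{enumerate}
\end{theorem}

Since $m(E^\flat)=\sum\ord c_r(E^\flat)$, part (1) contains the $\mu$-part of the main conjecture for $E^\flat$. Part (2) is the $l$-part of the Birch and Swinnerton-Dyer formula for almost all twists of $E^\flat$. Unlike the curve in Greenberg's conjecture, $E^\flat$ depends on $K$, and Hamieh's question has a negative answer (Section 7). We work over $\Q$ only, and the exceptional set in (2) is not effective.

We now describe the proof. We replace the Jacobian of a Shimura curve by an isogenous abelian variety which absorbs all congruence coverings. A theorem of Prasad and Rapinchuk gives a form of Ihara's lemma for this variety (Section 3). With the equidistribution theorem of Cornut and Vatsal (Section 2), it shows that the Heegner class is non-zero in \emph{every} quotient of $E[l]$. This property takes the place of irreducibility in Kolyvagin's argument (Section 4). A level raising step in the manner of Bertolini and Darmon \cite{BD} then produces $E^\flat$ (Section 5). The same Selmer computation removes the Eisenstein error terms from the degree relations of Ribet and Takahashi \cite{RT,Ta} (Section 6), and this leads to \eqref{max} (Section 7).

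\section{Preliminaries and Notations}

Throughout, $l$ and $p$ are odd primes not dividing $Nd_K$, and $N^-$ is squarefree. In Sections 1--4 it may have any number of prime factors. We write $a_v$ for the Hecke eigenvalues of $E$, $\tau$ for a complex conjugation, and $\Fr$ for Frobenius. We treat two cases together.

\smallskip
\noindent\emph{Case I.} Here $l\neq p$, and $\chi:\Gamma\to k^*$ is a character of finite order whose values generate the finite field $k$ over $\F_l$. Statements in this case are made for $\chi$ of sufficiently large order.

\noindent\emph{Case II.} Here $l=p$ is ordinary, $k$ is the fraction field of $\F_p[[\Gamma]]$, and $\chi:\Gamma\to k^*$ is the tautological character. Cohomology is formed over $\F_p[[\Gamma]]$ and then tensored with $k$.
\smallskip

Put $V=E[l]\otimes k$, with its Weil pairing $e$. We define $\Sel(E,\chi)\subset H^1(K,V(\chi))$ by the Kummer conditions, except that at $v\mid p$ in Case II we use the cohomology of the kernel of reduction $V^+(\chi)$. The local cohomology vanishes at $v\mid N^+$, where $\chi(\Fr_v)$ has large or infinite order. It also vanishes at $v\mid p$ in Case I. The conditions for $\chi$ and $\chi^{-1}$ are orthogonal complements. They are also exchanged by $y\mapsto y^\tau$, where $y^\tau(g)=\tau y(\tau g\tau)$.

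For $S\mid N^-$, put
$$h_S(E')=\ord\frac{\Omega_{E'}}{\Omega_E}+\sum_{r\mid S}\ord c_r(E').$$
The next lemma is a twisted form of Cassels' formula.

\begin{lemma}\label{cassels}
In Case I, let $\psi:E'\to E''$ be an isogeny of degree $l$ in the class of $E$, with dual $\hat\psi$. The twisted Selmer groups of these isogenies satisfy
$$\dim\Sel_\psi(\chi)-\dim\Sel_{\hat\psi}(\chi^{-1})=h_{N^-}(E'')-h_{N^-}(E').$$
Along a chain of $l$-isogenies with cyclic composite, these differences are non-increasing.
\end{lemma}

\begin{proof}
By the Greenberg--Wiles formula, the left side is the sum over all places of the dimension of the local condition minus that of $H^0$. The complex place gives $-1$. A prime $r\mid N^-$ splits completely in $K_\infty$ and gives $\ord(c_r(E'')/c_r(E'))$.

Write $\psi^*\omega''=u\omega'$. The tower is unramified at $v\mid l$. There, $\psi$ acts on the logarithms of the formal groups as multiplication by $u$. On the points of the special fibres, its kernel and cokernel have the same composition factors as Galois modules, by Lang's theorem. So these places give $2\ord u$ in total. The other places give $0$. The formula follows, because $l\,\Omega_{E''}=u^2\Omega_{E'}$.

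If $\psi_2\psi_1$ is cyclic, then $\hat\psi_1$ maps $\ker\psi_2$ isomorphically onto $\ker\psi_1$. It carries each local condition for $\psi_2$ into that for $\psi_1$, since the local condition is the kernel of the map to the cohomology of the source curve. This proves the last assertion.
\end{proof}

Any two curves in the class are joined by a cyclic isogeny, and isogenies of degree prime to $l$ do not change $h_S$.

\section{Uniform Distribution of CM Points}

Let $K[c]$ be the ring class field of conductor $c$, and put $G(n)=\Gal(K[p^n]/K)$. Let $G_0$ be the torsion subgroup of $G(\infty)$, so that $\Gamma=G(\infty)/G_0$. Let $G(\infty)'$ be the countable subgroup generated by the Frobenius elements at primes not above $p$. Then $G_1=G_0\cap G(\infty)'$ is an $\F_2$-vector space with a basis given by uniformizers $\varpi_q\in K_q$ for $q\mid d_K$; see \cite{CV2}. We fix representatives $\cR\ni1$ in $\hat K^*$ for $G_0/G_1$. We also fix a \emph{square} $\gamma\in\hat K^*$ whose image lies outside $G_0G(\infty)'$.

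Let $B$ be a quaternion algebra over $\Q$ containing $K$. Let $R\supset O_K$ be an Eichler order of reduced discriminant prime to $pd_K$, and put $U=\hat R^*$. Identify $R_p$ with $\mathrm{End}(O_{K,p})$ using the basis $1,\sqrt{-d_K}$. Put
$$x_n=\begin{pmatrix}1&0\\0&p^n\end{pmatrix}\in B_p^*,\qquad z_n=[\gamma x_n]-[x_n].$$
Set $z_n^*=z_n$ in Case I, and $z_n^*=\alpha^{-n}(z_n-\alpha^{-1}z_{n-1})$ in Case II.

In the rest of this section $B$ is definite. For an open subgroup $U'\subset U$, let $Y_{U'}=B^*\backslash\hat B^*/\hat\Q^*U'$. A \emph{fibre} will mean a fibre of the map induced on $Y_{U'}$ by the reduced norm.

\begin{theorem}[{\cite[Corollary 2.10]{CV1}}]\label{cv}
Let $\rho_1,\dots,\rho_j\in\hat K^*$ be distinct in $G(\infty)/G(\infty)'$. For $n\gg0$, the set $\{(\sigma\rho_ix_n)_i:\sigma\in\hat K^*\}\subset Y_{U'}^j$ is a union of products of fibres.
\end{theorem}

Let $\cS$ be the space of locally constant $\overline{\F}_l$-valued functions on $B^*\backslash\hat B^*/\hat\Q^*$, modulo those which factor through the reduced norm. Since $\gamma$ is a square, $\theta(\sigma z_n)$ is well defined for $\theta\in\cS$.

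If $B$ is split at $v$, then $\cS$ has no non-zero vector fixed by $SL_2(\Q_v)$. Indeed, let $f$ represent such a vector. Then $g\mapsto gf-f$ is a homomorphism from a perfect group to an abelian group, so it is zero. Strong approximation now shows that $f$ factors through the norm.

For an $\F_l$-valued $\theta\in\cS^U$, define
$$\mathrm{a}(\theta,\chi)=\sum_{\sigma\in G(n)}\chi(\sigma)\theta(\sigma z_n^*)\in k.$$
In Case I, $p^n$ is the conductor of $\chi$. In Case II we assume $T_p\theta=a_p\theta$ and take the limit over $n$ in $\F_p[[\Gamma]]$. The following argument is that of \cite{V2,CV2,Ham}, carried out in $\cS$.

\begin{proposition}\label{gross}
If $\theta\neq0$, then $\mathrm{a}(\theta,\chi)\neq0$.
\end{proposition}

\begin{proof}
First let $\theta'\in\cS$ be non-zero and fixed by an Iwahori subgroup at a prime dividing $d_K$. We claim that for $n\gg0$ there is $\sigma$ with
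\begin{equation}\label{claim}
\sum_{\rho\in\cR}\theta'(\sigma\rho z_n)\neq0.
\end{equation}
The norms of the points $\sigma x_n$ fill a coset of the kernel of the quadratic character of $K$. This character is non-trivial on the determinants of the Iwahori subgroup. Hence $\theta'$ is non-constant on the fibre of some $\sigma x_n$. Theorem \ref{cv}, applied to $\cR\cup\gamma\cR$, lets us move $\sigma x_n$ in that fibre while the other points in \eqref{claim} stay fixed. This proves the claim.

Summing over $G_1$ replaces $\theta$ by $\theta_1=\prod_{q\mid d_K}(1+\varpi_q)\theta$, which is fixed by Iwahori subgroups at these primes. Each operator $1+\varpi_q$ is injective on $\cS^{U_q}$. Indeed, a vector in its kernel is fixed by $U_q$ and by $\varpi_qU_q\varpi_q^{-1}$, hence by $SL_2(\Q_q)$. So $\theta_1\neq0$.

In Case II, the vector $\theta'=\theta_1-\alpha^{-1}x_1^{-1}\theta_1$ is non-zero for the same reason. The sums \eqref{claim} are $\alpha^n$ times the coefficients of $\mathrm{a}(\theta,\chi)$ at level $n$, and we are done.

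In Case I, let $k_0=\F_l(\mu_p)$, and let $p^m$ be the number of $p$-power roots of unity in $k_0$. The trace from $k$ to $k_0$ kills all other $p$-power roots of unity, and $[k:k_0]$ is a power of $p$. The subgroup on which $\chi$ is $k_0$-valued is $G_0\times\ker(G(n)\to G(n-m))$. The second factor consists of the elements $1+ap^{n-m}\sqrt{-d_K}$ with $a\in\Z/p^m$, and for $n\geq2m$,
$$(1+ap^{n-m}\sqrt{-d_K})\,x_n\in x_n\,u(a/p^m)\,U_p,\qquad u(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix}.$$
So the trace of $\chi(\sigma)^{-1}\mathrm{a}(\theta,\chi)$ is a unit times the sum \eqref{claim} for
$$\theta'=\theta_\xi=\sum_a\xi(a)u(a/p^m)\theta_1,$$
where $\xi$ is one of the finitely many faithful characters of $\Z/p^m$.

The diagonal matrices in $U_p$ permute the $\theta_\xi$ transitively. If one of them vanished, summing over $\xi$ would give $p\theta_1=\sum_{a\bmod p}u(a/p)\theta_1$. Then $\theta_1$ would be fixed by $U_p$ and $u(1/p)$, hence by $SL_2(\Q_p)$. This is impossible.
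\end{proof}

\section{Shimura Curves and Their Congruence Coverings}

Now let $B$ be indefinite of discriminant $D$, and let $R$ have level $M$, with $l\nmid DM$. Let $X_{U'}/\Q$ be the complete Shimura curve of level $\hat\Q^*U'$. Let $J_{U'}$ be its Jacobian, and put $J=J_U$. The curve $X_U$ is geometrically connected.

For $U'$ normal in $U$, the cokernel of $T_lJ_{U'}\to T_lJ$ is a quotient of the covering group of a geometric component. It is therefore a quotient of the abelianization of the norm one group $\hat R^1$. The $l$-part of that abelianization is finite and comes from the primes dividing $lDM$. We may thus fix a torsion-free principal congruence subgroup $U'$, of level a power of $lDM$, such that the image of $T_lJ_{U'}$ does not change when $U'$ is made smaller. Let $A\to J$ be the isogeny of $l$-power degree with
$$T_lA=\mathrm{im}(T_lJ_{U'}\to T_lJ).$$

The variety $A$ has good reduction outside $DM$. A divisor on any of the smaller-level curves which has degree zero on each component defines a point of $A$, and translating the divisor by $U$ does not change this point. The operators $T_v$ for $v\nmid DM$ and the Atkin--Lehner involutions $W_r$ act on $A$, compatibly with their action on divisors. The components and their covering transformations are defined over $\Q^{\mathrm{ab}}$. Hence
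\begin{equation}\label{abelian}
(g-1)T_lJ\subset T_lA\qquad\text{for }g\in\Gal(\overline\Q/\Q^{\mathrm{ab}}).
\end{equation}
By Shimura's reciprocity law, the divisor $z_n$ of CM points defines a point $z_n\in A(K[p^n])$.

We next recall the bad reduction of these curves \cite{BC,Car,KM,Ri}. Let $r$ divide $DM$ exactly once. Let $\cG$ be the dual graph of $X_U$ at $r$. Let $\cG'$ be that of the curve with level $U'$ away from $r$ and level $U_r$ at $r$.

The edges of $\cG$ are the ideal classes of an Eichler order of reduced discriminant $DM$, in the definite algebra obtained by changing the invariants of $B$ at $r$ and $\infty$. An edge $x$ has length $w_x$, half the order of its unit group. The character group of $J$ at $r$ is $H_1(\cG,\Z)$, with monodromy pairing $\sum w_xn_xn_x'$. If $r\mid M$, each component of $\cG'$ has two vertices. If $r\mid D$, each component is a bipartite quotient of the tree of $PGL_2(\Q_r)$. In the latter case the points $\sigma x_n$ reduce to vertices of one colour, which we call \emph{even}. The even vertices form a set $Y_{U'}$ for the definite algebra of discriminant $D/r$, with maximal level at $r$, and $\sigma x_n$ reduces to the point of the same name.

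\begin{lemma}\label{graph}
After tensoring with $\Z_l$, the period lattice of $A$ at $r$ is the image of $H_1(\cG',\Z_l)$. Suppose that $r\mid D$. Then integration along paths gives a $U$-invariant, Hecke-equivariant map $\vartheta$ from the divisors on the even vertices, of degree zero on each component, to the component group $\Phi_r(A)\otimes\Z_l$. The component of the point of $A$ defined by a divisor of such CM points is the image under $\vartheta$ of its reduction.
\end{lemma}

\begin{proof}
The period lattice of $J_{U'}$ is the first homology of the Berkovich space of $X_{U'}$. It surjects onto that of $A$ at $l$, because $T_lJ_{U'}\to T_lA$ is onto.

It also surjects onto $H_1(\cG',\Z_l)$. For $r\mid M$, this holds because within a geometric component the Igusa curves are irreducible and all pass through every supersingular point. For $r\mid D$, the norm one elements have $2$-power index in the fundamental group of a component of $\cG'$. They preserve each geometric component of Drinfeld's covering, since $SL_2(\Q_r)$ has no finite quotient. So the corresponding loops lift.

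The component of a difference of two points is the integral along a path joining them, modulo periods. By the above it may be computed in $\cG'$. By Theorem \ref{cv} for $\{1,\gamma\}$, any difference of even vertices in one component is, up to $U$, the reduction of some $\sigma z_n\in A(K_r)$. So all these integrals lie in $\Phi_r(A)\otimes\Z_l$.
\end{proof}

Suppose now that $\bar\pi:T_lA\to E[l]$ is a Galois-equivariant surjection. It defines an isogeny $\psi:A'\to A$ with kernel $E[l]$. We write
$$\kappa:A(H)\to H^1(H,E[l])$$
for the connecting map over a field $H$.

Let $\Sigma$ be the set of primes $t\nmid lpNDM$ which are inert in $K$ and split completely both in $\Q(E[l])$ and in the field of constants of $X_{U'}$. These two fields are unramified at the primes dividing $d_K$, so $\Sigma$ is a Chebotarev class with finitely many primes removed. For $t\in\Sigma$, the supersingular points of $X_{U'}$ are defined over $\F_{t^2}$. They form a set $Y_{U'}$ for the definite algebra of discriminant $Dt$. For a linear form $\beta:E[l]\to\F_l$, the rule
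$$\theta_{t,\beta}(Z)=\beta\big(\kappa(Z)(\Fr_t^2)\big)$$
defines an element of $\cS^U$.

The following is a weak form of Ihara's lemma \cite{Ih} which needs no irreducibility. Its proof uses this case of the theorem of Prasad and Rapinchuk \cite{PR}: \emph{if $B$ splits at a set $\Sigma$ of primes containing all but finitely many primes of a Chebotarev class, then every finite-index subgroup of a $\Sigma$-arithmetic subgroup of $B^1$ is a congruence subgroup.}

\begin{proposition}\label{ihara}
If $\beta\neq0$, then $\theta_{t,\beta}\neq0$ for some $t\in\Sigma$.
\end{proposition}

\begin{proof}
Let $c\in H^1(X_{U'},\F_l)$ be the class defined by $\beta\bar\pi$. It gives a homomorphism on $\Delta=B^1\cap U'$. By the choice of $U'$, this homomorphism is non-zero on every congruence subgroup.

Suppose that $\theta_{t,\beta}=0$. Since $\Fr=\Fr_t$ acts trivially on $E[l]$, the class $c$ factors through $T_lJ_{U'}/(\Fr-1)=J_{U'}(\F_t)\otimes\Z_l$. It therefore comes from the Lang covering $\Fr-1$ of $J_{U'}$, and $\theta_{t,\beta}(Z)=c((1+\Fr)Z)$.

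Let $d_1,d_2$ be the degeneracy maps from the curve with added $\Gamma_0(t)$-structure, and map that curve to $J_{U'}$ by $d_1-d_2$. Its special fibre consists of two copies of $X_{U'}$, with each supersingular point $x$ of the first glued to $\Fr x$ on the second. Let $f:X_{U'}\to J_{U'}$ be an Albanese map over $\F_t$. On the two copies, $d_1-d_2$ equals $(1-\Fr)f$ and $(\Fr-1)f$. So the Lang covering has the sections $-f$ and $f$ there, and at the node $x$ these differ by $(1+\Fr)f(x)$.

By hypothesis, $c$ of this difference is constant on each connected component. Thus $d_1^*c-d_2^*c$ vanishes on the geometric special fibre. By proper base change it vanishes on the generic fibre. Choose $b\in B^*$ of positive norm in $\hat\Q^*\mathrm{diag}(t,1)_tU'$, which is possible because $t$ splits in the field of constants. We have shown that
\begin{equation}\label{inv}
c(g)=c(b^{-1}gb)\qquad\text{for }g\in\Delta\cap b\Delta b^{-1}.
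\end{equation}

Suppose that this holds for every $t\in\Sigma$. For a set $T$ of primes, a subscript $T$ will mean that the integrality conditions at $T$ are dropped. For finite $T\subset\Sigma$ and $t\in\Sigma\setminus T$, strong approximation gives
$$\Delta_{T\cup\{t\}}=\Delta_T*_{\Delta_T\cap b\Delta_Tb^{-1}}b\Delta_Tb^{-1}.$$
A Borel subgroup normally generates $SL_2(\F_t)$. It follows by induction that $\Delta$ normally generates $\Delta_T$. In the same way, $\Delta\cap b\Delta b^{-1}$ normally generates $\Delta_T\cap b\Delta_Tb^{-1}$.

So an extension of $c$ to $\Delta_T$ is unique, and it satisfies \eqref{inv} on the amalgamated subgroup. It therefore extends to $\Delta_{T\cup\{t\}}$. Hence $c$ extends to $\Delta_\Sigma$. By \cite{PR} it vanishes on a congruence subgroup, which is a contradiction.
\end{proof}

\section{Heegner Classes and Selmer Groups}

Fix $n_0$ such that $l^{n_0-1}$ kills the finite groups $H^1(K_r,E')[l^\infty]$, for all $r\mid N^-$ and all $E'$ isogenous to $E$. In this section $M=N^+$. We are given a Galois-equivariant surjection
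$$\pi:T_lA\to E[l^{n_0}],\qquad \pi T_v=a_v\pi\quad(v\nmid DM),$$
in one of two situations.
\begin{enumerate}
\item[(i)] $D=N^-$.
\item[(ii)] $D=N^-s$ for an inert prime $s\nmid lpN$ with $s+1\equiv a_s\equiv0\bmod l$, and $\pi W_s=\pm\pi$.
\end{enumerate}
We let $\bar\pi$ be the reduction of $\pi$ modulo $l$.

Let $\cL_v$ be the local conditions of Section 1, with one change in situation (ii). There $\Fr_s$ acts on the toric part of $T_lA$ as $\pm sW_s$. So $\bar\pi$ maps the toric part into an eigenline $C\subset E[l]$ of $\Fr_s$, and we put $\cL_s=H^1(K_s,C\otimes k)$. This is a maximal isotropic plane, so $\cL$ is still self-dual.

\begin{lemma}\label{local}
For $r\mid D$ we have $\kappa(A(K_r))\subset\cL_r$. Over any finite extension of $K_v$, the image of $\kappa$ is unramified if $v\nmid lDM$, and finite flat if $v\mid l$.
\end{lemma}

\begin{proof}
For $r\mid N^-$ the classes lift to $H^1(K_r,E[l^{n_0}])$, so they die in $H^1(K_r,E)$. At $s$, every point of $A(K_s)$ comes from the uniformizing torus. Outside $DM$ the variety $A$ has good reduction. At $l$, the map $A[l]\to E[l]$ extends to the finite flat models over $\Z_l$ by Raynaud's theorem.
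\end{proof}

Let $y\in H^1(K,V(\chi))$ be the $\chi$-twisted corestriction of $\kappa(z_n^*)$ from $K[p^n]$. As before, $p^n$ is the conductor in Case I and we pass to the limit in Case II. Let $F$ be the extension of $K$ cut out by $E[l]$ and $\chi$.

Choose $g_0\in G_{K(E[l])}$ such that $\zeta=\chi(g_0)$ satisfies $\zeta^4\neq1$. It is central in $\Gal(F/K)$ and acts on $V(\chi)$ as $\zeta$. Hence restriction from $K$ to $F$ is injective on $H^1$.

\begin{proposition}\label{span}
The set $y(G_F)$ spans $V$ over $k$.
\end{proposition}

\begin{proof}
The span is stable under $G_K$, which has the same image in $\mathrm{Aut}(E[l])$ as $G_\Q$. So it is stable under $\tau$. If it is proper, it is killed by one of the two $\tau$-eigenforms $\beta:E[l]\to\F_l$.

For each of these forms choose $t$ by Proposition \ref{ihara}. Then $\Fr_t^2\in G_F$. The points $\sigma x_n$ reduce to the supersingular points of the same name, so
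$$\beta(y(\Fr_t^2))=\mathrm{a}(\theta_{t,\beta},\chi).$$
This is non-zero by Proposition \ref{gross}.
\end{proof}

We now carry out the first step of Kolyvagin's construction (see \cite{Gro}), with $\psi$ in place of multiplication by $l$. Let $q\nmid lpDM$ be a prime with a Frobenius element $\Fr_q\in\tau G_{K(E[l])}$. Let $z_n(q)\in A(K[qp^n])$ be the right translate of $z_n$ by $\mathrm{diag}(1,q)\in B_q^*$. Write $z=z_n$ and $z'=z_n(q)$.

The group $\Gal(K[qp^n]/K[p^n])=\langle\sigma\rangle$ has order $q+1$. The trace of $z'$ is $T_qz$, and $z'\equiv\Fr_qz$ modulo the primes above $q$. Since $\bar\pi$ kills $q+1$ and $T_q$, there are $a,b:A\to A'$ with $\psi a=q+1$ and $\psi b=T_q$. The point $P=az'-bz$ has trace zero, and
$$(\sigma-1)\sum_{i=1}^{q}i\sigma^iz'=\psi P.$$
Choose $Q$ with $\psi Q=\sum i\sigma^iz'$. Then
$$g\mapsto(g-1)Q-\sum_{0\leq j<i}\sigma^jP\qquad(g|_{K[qp^n]}=\sigma^i)$$
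is a cocycle over $K[p^n]$ with values in $E[l]$. The construction is additive in $(z,z')$ and commutes with $T_p$ and with corestriction. So it gives a class $y_q\in H^1(K,V(\chi))$, in the same way as $\kappa$ gave $y$.

\begin{lemma}\label{derived}
The class $y$ satisfies $\cL$ everywhere, and $y_q$ satisfies $\cL$ away from $q$. The value of $y_q$ on a suitable generator of tame inertia at $q$ is $\tau y(\Fr_q^2)$.
\end{lemma}

\begin{proof}
Over $K[qp^n]$ the cocycle becomes $\kappa(\sum i\sigma^iz')$. The primes of $D$ split completely in that field, and $K[qp^n]/K[p^n]$ is unramified away from $q$. So the first assertion follows from Lemma \ref{local}. At $v\mid p$ in Case II, note that the images of our classes in the \'etale quotient of $E[p]$ are unramified at every layer. Limits of such classes form a finite module, which vanishes over $k$.

On an inertia element above $\sigma$, the cocycle reduces to $-(a\Fr_q-b)z$. The Eichler--Shimura relation gives
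$$T_q-(q+1)\Fr_q=(\Fr_q-T_q)(\Fr_q^2-1).$$
Apply this to an $l$-th division point of the reduction of $z$, and then apply $\bar\pi$. Since $\bar\pi T_q=0$, we obtain $\Fr_q\kappa(z)(\Fr_q^2)$. The same holds for all conjugates of $z$, and the lemma follows.
\end{proof}

The second assertion below adapts an idea of Jetchev \cite{Je}.

\begin{theorem}\label{selmer}
We have $H^1_\cL(K,V(\chi))=ky$. In Case I, for each $r\mid D$, the space $\cL_r$ is spanned by the images under $\kappa$ of the conjugates of the points $z_n$ and $z_n(q)$.
\end{theorem}

\begin{proof}
Let $\cL'$ be either $\cL$, or the conditions obtained by replacing $\cL_r$ with the span in the statement. Lemma \ref{derived} holds for $\cL'$. Let $x\in H^1(K,V(\chi^{-1}))$ satisfy the conditions orthogonal to $\cL'$. We show that $x^\tau\in ky$.

Global reciprocity for $x$ and $y_q$ gives $e(x(g^2),\tau y(g^2))=0$ for $g=\Fr_q$. By Chebotarev's theorem and continuity, this holds for all $g\in\tau G_{K(E[l])}$. Taking $g=\tau h$ with $h\in G_F$, we get
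$$e\big(x(h)+\tau x^\tau(h),\ \tau y(h)+y^\tau(h)\big)=0.$$
Conjugating $h$ by $g_0^i$ multiplies $y(h)$ and $x^\tau(h)$ by $\zeta^i$. It multiplies $x(h)$ and $y^\tau(h)$ by $\zeta^{-i}$. As $\zeta^2$, $1$ and $\zeta^{-2}$ are distinct, the coefficient of $\zeta^{2i}$ vanishes:
$$e(x^\tau(h),y(h))=0\qquad(h\in G_F).$$

So the $k$-span of the group of pairs $(y(h),x^\tau(h))$ is totally isotropic for the non-degenerate quadratic form $(v,v')\mapsto e(v',v)$ on $V\oplus V$. It has dimension at most two, and it projects onto the first factor by Proposition \ref{span}. It is therefore the graph of an endomorphism which preserves every line, that is, of a scalar. Thus $x^\tau\in ky$ on $G_F$, and hence over $K$.

For $\cL'=\cL$ this is the first assertion. Suppose that we are in Case I and $\cL'\neq\cL$. The Selmer group of $\cL$ and its dual have the same dimension. So, by the Greenberg--Wiles formula, the dual Selmer group of $\cL'$ is strictly larger than $H^1_{\cL'}(K,V(\chi))$. But the former has dimension at most one, and the latter contains $y$. This is a contradiction.
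\end{proof}

\section{A Level Raising Step}

From now on $N^-$ has an odd number of prime factors. Let $S\mid N^-$ also have an odd number. We let $\phi_S$ be the eigenform attached to $E$ on the ideal classes of an Eichler order of level $N/S$, in the definite algebra of discriminant $S$. It is normalized to take coprime integer values.

\begin{proposition}\label{raise}
There are a prime $s$, a curve $E^\flat$ isogenous to $E$, and a surjection $\pi:T_lA\to E^\flat[l^{n_0}]$ as in situation \textup{(ii)}.
\end{proposition}

\begin{proof}
Let $n$ be large. Choose $s\nmid lpN$ whose Frobenius on $K(E[l^n])$ is $\tau$, so that $s+1\equiv a_s\equiv0\bmod l^n$. Take $D=N^-s$ and $M=N^+$. Below, $O(1)$ depends only on $E$ and $l$.

The even vertices of the graph $\cG$ at $s$ form the domain of $\phi=\phi_{N^-}$. Let $o(x)$ be the even end of an edge $x$, and consider the chain $\sum_x(12/w_x)\phi(o(x))x$. Its boundary is divisible by $s+1$ at the even vertices and by $a_s$ at the odd ones. So it is a Hecke eigenvector in $H_1(\cG,\Z/l^n)$ of order at least $l^{n-1}$. The same is true of its projection to one of the eigenspaces $W_s=\epsilon$.

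This projection is a linear form on the toric part of $T_lJ$. On the $\epsilon$-eigenspace, a Frobenius element at $s$ acts on the toric part and on the quotient by scalars with ratio $s\equiv-1\bmod l$. So the toric part is a direct summand as a Hecke module. It follows that
$$P=T_lJ/(l^n,\ W_s-\epsilon,\ T_v-a_v:v\nmid Ns)$$
has exponent at least $l^{n-1}$.

We next use an approximate form of the argument of Boston, Lenstra and Ribet \cite{BLR}. Let $\rho$ be the representation on $T_lE$. It is absolutely irreducible over $\Q_l$. By the Eichler--Shimura relation and Chebotarev's theorem, $P$ is a module over
$$\mathcal{A}=\Z_l[G_\Q]/(g+g^*-\tr\rho(g)),\qquad g^*=\det\rho(g)\,g^{-1}.$$
The involution $*$ acts on $\mathcal{A}$. It satisfies $a+a^*=\tr\rho(a)$, and hence $aa^*=\det\rho(a)$.

If $\rho(a)=0$, then $a^*=-a$ and $(ab)^*=-ab$, so $ab=b^*a$ for all $b$. Computing $abb'$ in two ways shows that every commutator in $\mathcal{A}$ kills $a$. Some commutator has non-zero determinant. So $\ker\rho$ is killed by $l^{O(1)}$, and $\bar P=P/(\ker\rho)P$ has exponent $l^{n-O(1)}$.

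The ring $\rho(\mathcal{A})$ contains $l^ce_{ij}$ for the matrix units $e_{ij}$ and some $c=O(1)$. For a linear form $f:\bar P\to\Q_l/\Z_l$ and $i\in\{1,2\}$, the map
$$v\mapsto\big(f(l^ce_{i1}v),f(l^ce_{i2}v)\big)\in E[l^\infty]$$
is Galois-equivariant. Since $e_{11}+e_{22}=1$, its image has exponent $l^{n-O(1)}$ for a suitable choice of $f$ and $i$.

The group $\rho(\Gal(\overline\Q/\Q^{\mathrm{ab}}))\subset SL_2(\Z_l)$ is non-trivial and normal in an irreducible group. So it contains an element without the eigenvalue $1$. By \eqref{abelian}, the image $I\subset E[l^\infty]$ of $T_lA$ still has exponent $l^{n-O(1)}$.

The degrees of cyclic isogenies from $E$ are bounded, so $I\supset E[l^{n_0}]$ when $n$ is large. Put $E^\flat=E/I$. Then $I=T_lE^\flat/T_lE$ surjects onto $E^\flat[l^{n_0}]$, and this gives $\pi$.
\end{proof}

\begin{theorem}\label{vanish}
In both Case I and Case II we have $\Sel(E^\flat,\chi)=0$. Moreover, $E^\flat$ maximizes $h_{N^-}$.
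\end{theorem}

\begin{proof}
Apply Section 4 to $E^\flat$. For a point of $A(K_s)$, the restriction to inertia of its image under $\kappa$ depends only on its component in $\Phi_s(A)$. Composing with the map $\vartheta$ of Lemma \ref{graph}, we get a Hecke eigenvector $\theta\in\cS^U\otimes C$ for the definite algebra of discriminant $N^-$. It does not depend on $p$.

The space $\cL_s$ contains ramified classes. So $\theta\neq0$, by the second assertion of Theorem \ref{selmer}. (If $l=p$, we apply that assertion to the tower at an auxiliary odd prime $p'\nmid lNsd_K$.) The restriction of $y$ to inertia at $s$ is $\mathrm{a}(\theta,\chi)$. Hence $y$ is ramified at $s$, by Proposition \ref{gross}.

Let $x\in\Sel(E^\flat,\chi^{-1})$. It is unramified at $s$, and its local pairing with $y$ vanishes at all other places. By reciprocity, $x(\Fr_s^2)$ is orthogonal to $C$, so it lies in $C\otimes k$. Thus $x$ satisfies $\cL$, and $x\in ky^\tau$ by Theorem \ref{selmer}. Since $y^\tau$ is ramified at $s$, we get $x=0$. Applying $\tau$ gives the first assertion.

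In Case I, again with $p'$ if necessary, it follows that $\Sel_\psi(\chi)=0$ for every $l$-isogeny $\psi$ with source $E^\flat$. By Lemma \ref{cassels}, $h_{N^-}$ is non-increasing along every cyclic chain starting at $E^\flat$.
\end{proof}

\section{Degrees of Parametrizations}

Let $D\mid N^-$ have an even number of prime factors, and let $M=N/D$. Let $E_D$ be the quotient of $A$ with connected kernel which is isogenous to $E$. The quasi-homomorphism $\pi_D:J\dashrightarrow A\to E_D$ has a degree $\delta_D=\pi_D\pi_D^\vee\in\Q$. These objects do not depend on $K$.

In this section we use an auxiliary imaginary quadratic field, unramified at $l$, in which the primes of $D$ are inert and those of $M$ split. We also use an auxiliary prime in Case I. Then $E_D$ is in situation (i).

For $D=1$ the next result is the good-prime part of Stevens' conjecture \cite{St}; compare Vatsal \cite{V3}.

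\begin{proposition}\label{optimal}
If $E_D\to E'$ is a cyclic isogeny of degree $d$, then $h_D(E')\leq h_D(E_D)-\ord d$.
\end{proposition}

\begin{proof}
Let $\psi$ be an $l$-isogeny with source $E_D$. The group $\Sel_\psi(\chi)$ embeds in $\Sel(E_D,\chi)=ky$, and its classes take their values in a line. So it is zero, by Proposition \ref{span}. By the same proposition, $y$ has non-zero image in $\Sel_{\hat\psi}(\chi)\simeq\Sel_{\hat\psi}(\chi^{-1})$. Lemma \ref{cassels} shows that $h_D$ drops by at least one at this step, and hence at every later step.
\end{proof}

Let $S\mid N^-$ have an odd number of prime factors. Let $\nu_S$ be the largest integer such that $\phi_S$ is constant modulo $l^{\nu_S}$, and let $(\phi_S,\phi_S)=\sum\phi_S(x)^2/w_x$. We put
$$\eta(S)=\ord(\phi_S,\phi_S)-2\nu_S,\qquad\eta(D)=\ord\delta_D.$$

\begin{proposition}\label{degree}
Let $r\mid N^-$. If $r\nmid D$, then $\eta(Dr)=\eta(D)-\ord c_r(E_D)$. If $r\mid D$, then $\eta(D/r)=\eta(D)+\ord c_r(E_D)$.
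\end{proposition}

\begin{proof}
Let $S$ be $Dr$ or $D/r$ respectively, and write $c=c_r(E_D)$. By multiplicity one, $\pi_D$ pulls a generator of the character group of $E_D$ at $r$ back to $j\sum(\phi_S(x)/w_x)x$ for some $j\in\Q^*$. Its integral along the edge $x$ is $j\phi_S(x)$. As in \cite{RT,Ta}, functoriality of the monodromy pairing gives
\begin{equation}\label{monodromy}
\delta_D\,c=j^2(\phi_S,\phi_S).
\end{equation}
By Lemma \ref{graph}, the integrals over the loops of $\cG'$ generate $c\Z_l$.

Suppose that $r\nmid D$. The loops of $\cG'$ are generated by differences of edges in one component, and the edges of a component surject onto those of $\cG$. Hence $\ord c=\ord j+\nu_S$, and \eqref{monodromy} gives the first formula.

Suppose that $r\mid D$. Let $\mathfrak{a}$ be the fractional ideal of $\Z_l$ generated by the integrals along paths between even vertices. It is $j$ times the ideal generated by the differences $\phi_S(x)-\phi_S(x')$, for edges with a common odd end. Modulo this last ideal, $\phi_S$ is fixed by one maximal compact subgroup at $r$. Being an eigenvector of $W_r$, it is fixed by the adjacent one too, so it is constant. Hence $\mathfrak{a}=jl^{\nu_S}\Z_l$.

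By Lemma \ref{graph} we have $c\Z_l\subset\mathfrak{a}\subset\Z_l$. Moreover, $\mathfrak{a}/c\Z_l$ contains the components in $\Phi_r(E_D)\otimes\Z_l=\Z_l/c\Z_l$ of all conjugates of the points $z_n$ and $z_n(q)$. If $\mathfrak{a}\neq\Z_l$, these points lie in a proper subspace of $E_D(K_r)/l$, contrary to Theorem \ref{selmer}. So $\ord j=-\nu_S$, and \eqref{monodromy} gives the second formula.
\end{proof}

\begin{theorem}\label{constant}
The quantity $\eta(S)+\max_{E'}h_S(E')$ is the same for all divisors $S$ of $N^-$.
\end{theorem}

\begin{proof}
An isogeny of degree $d$ changes $\ord c_r$ by at most $\ord d$. So, by Proposition \ref{optimal}, the curve $E_D$ maximizes $h_D$, and also $h_{Dr}$ if $r\nmid D$ and $h_{D/r}$ if $r\mid D$. In passing from $D$ to $Dr$ or $D/r$, the maximum therefore changes by $\ord c_r(E_D)$ or $-\ord c_r(E_D)$. By Proposition \ref{degree}, $\eta$ changes by the opposite amount.
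\end{proof}

\section{Computing $\ord L^{\mathrm{al}}(E,\chi)$}

Let $f$ be the newform of $E$, with Petersson norm $(f,f)$ on $\Gamma_0(N)$. Write $\phi=\phi_{N^-}$ and $\nu=\nu_{N^-}$. For a complex character $\chi$ of conductor $p^n>1$, put $P_\chi(\phi)=\sum_{\sigma\in G(n)}\chi(\sigma)\phi(\sigma x_n)$. The formula of Gross and Waldspurger, in the form of \cite[Theorem 1.2]{CST}, reads
\begin{equation}\label{value}
L^{\mathrm{al}}(E,\chi)=\frac{8\pi^2(f,f)}{\Omega_E}\cdot\frac{P_\chi(\phi)P_{\chi^{-1}}(\phi)}{(\phi,\phi)}.
\end{equation}

\begin{lemma}\label{base}
We have $\ord\big(8\pi^2(f,f)/\Omega_E\big)=\eta(1)+\max_{E'} h_1(E')$.
\end{lemma}

\begin{proof}
Let $E_0$ be the optimal quotient of $J_0(N)$, with modular degree $\delta_0$ and Manin constant $c_0$. Then $8\pi^2c_0^2(f,f)=\delta_0\Omega_{E_0}$, and $l\nmid c_0$ by Mazur \cite{Ma}. Let $\psi:E_1\to E_0$ be induced by $A\to J$ for $D=1$, and write $\psi^*\omega_0=u\omega_1$. Then $\delta_0\Omega_{E_0}=u^2\delta_1\Omega_{E_1}$.

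The parabolic elements of $\Gamma_0(N)$ generate a subgroup whose congruence closure contains $\Gamma_1(N)$. So every unramified congruence covering of $X_0(N)$ is a quotient of $X_1(N)$, and Galois acts trivially on $T_lJ/T_lA$. Hence $\ker\psi$ consists of rational points. As $l$ is odd and good, $\psi$ is \'etale at $l$ and $\ord u=0$. Finally, $E_1$ maximizes $h_1$ by Proposition \ref{optimal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\phi=a+l^\nu\phi'$, where $a$ is an integer and $\phi'$ is integral and non-constant modulo $l$. Since $\mathrm{nrd}(U)=\hat\Z^*$, the function $\phi'$ defines a non-zero Hecke eigenvector $\theta\in\cS^U$.

Suppose that $l\neq p$. Then $P_\chi(\phi)=l^\nu P_\chi(\phi')$, and $(\chi(\gamma)^{-1}-1)P_\chi(\phi')$ reduces modulo $\lambda$ to $\mathrm{a}(\theta,\chi)$. By Proposition \ref{gross}, $\ord P_\chi(\phi)=\nu$ for almost all $\chi$. Now \eqref{value}, Lemma \ref{base} and Theorem \ref{constant} give
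$$\ord L^{\mathrm{al}}(E,\chi)=\eta(1)+\max h_1-\eta(N^-)=\max h_{N^-}=m(E).$$

Suppose that $l=p$. Let $\Theta\in\Z_p[[\Gamma]]$ be the limit of the elements
$$\alpha^{-n}\sum_{\sigma\in G(n)}\big(\phi(\sigma x_n)-\alpha^{-1}\phi(\sigma x_{n-1})\big)[\sigma].$$
Then $(\gamma^{-1}-1)\Theta$ is $p^\nu$ times an element which reduces to $\mathrm{a}(\theta,\chi)\neq0$. So $\mu(\Theta)=\nu$. The function $L_p(E)$ is the right side of \eqref{value}, with the two sums replaced by $\Theta$ and its image under $\sigma\mapsto\sigma^{-1}$. The same computation gives $\mu(L_p(E))=m(E)$.

It remains to interpret Theorem \ref{vanish}, which already shows that $E^\flat$ attains the maximum. In Case I, the groups $\Sel(E^\flat,\chi)$ are the eigenspaces of $\Sel_l(E^\flat/K_n)\otimes k$. The group $\Sel_l$ surjects onto $\Sel_{l^\infty}[l]$. So no character of large order occurs in $\Sel_{l^\infty}(E^\flat/K_n)$, and these groups stabilize.

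In Case II, Shapiro's lemma shows that the corank of $\Sel_p(E^\flat/K_\infty)$ over $\F_p[[\Gamma]]$ is at most $\dim_k\Sel(E^\flat,\chi)=0$. Here we use that, at the finitely many primes above $p$, the Kummer condition is contained in the ordinary one up to a finite group. Thus $\Sel_{p^\infty}(E^\flat/K_\infty)[p]$ is finite. This means that the Selmer group is cotorsion with $\mu=0$.
\end{proof}

\begin{remark}\normalfont
The maximum in \eqref{max} cannot be replaced by the value at one distinguished curve. For an integer $t$, consider
$$E:\ y^2+(1-t)xy-ty=x^3-tx^2,$$
of discriminant $t^5(t^2-11t-1)$, which we take to be prime to $l=5$. Its quotient $E'$ by the $5$-torsion point $(0,0)$ has discriminant $t(t^2-11t-1)^5$. Suppose that $a$ primes of $N^-$ divide $t$ and $b$ divide $t^2-11t-1$. Then
$$h_{N^-}(E')-h_{N^-}(E)=b-a-1.$$
If $b\geq a+3$, then $m(E)>\sum\ord c_r(E)$, so the Tamagawa sum of Theorem \ref{pw} is too small. If $|t|>1$ and $t^2-11t-1$ has at least three prime factors, the difference takes both signs as $K$ varies. By Lemma \ref{cassels}, $E^\flat$ then lies on different sides of the isogeny $E\to E'$ for different $K$.
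\end{remark}

\begin{remark}\normalfont
The question at the end of \cite[Section 6]{Ham} asks whether $\nu$ equals the depth of the congruence $a_v\equiv v+1$. It need not. The curve $y^2+xy+y=x^3+x^2+1$ has conductor $38$ and a rational point of order $5$, so the depth at $l=5$ is positive. Take $K=\Q(\sqrt{-7})$, so that $N^+=2$ and $N^-=19$. The reduction at $2$ is split, so $W_2\phi=-\phi$. Therefore $\phi$ is not a non-zero constant modulo $5$, and $\nu=0$.
\end{remark}

\end{document}
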